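\documentclass[11pt]{article}

\usepackage{geometry}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand\E{\mathop{\mathbf{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\mathbf{val}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\MI}{\mathrm{MI}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\tques}{\mathsf{question}}
\newcommand{\tlab}{\mathsf{label}}
\newcommand{\twalk}{\mathsf{walk}}
\newcommand{\tgreedy}{\mathsf{greedy}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Near-Optimal Parallel Repetition of $k$-Player Projection Games}
\author{Claude}
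\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the worst-case rate of parallel repetition for $k$-player projection games, at all values, up to a factor polylogarithmic in $k$. If the game has value $v$, then $n$ copies have value at most $v^{\Omega((1-v)n/(k\log^7k))}$, whatever the size of the game. For $v=1-\eps$ with $\eps\le k^{-5}$ we prove the bound $\exp(-\Omega(\eps^2n/k))$, whose exponent is optimal up to an absolute constant.
\end{abstract}

\section{Introduction}

We study how fast parallel repetition lowers the value of a multiplayer projection game, as a function of the value and the number of players.

A $k$-player game $G$ consists of finite question sets $\mathcal{X}_i$, finite answer sets $\mathcal{A}_i$, a distribution $\mu$ on $\mathcal{X}_1\times\cdots\times\mathcal{X}_k$, and a predicate. The verifier draws $q=(x^1,\ldots,x^k)\sim\mu$. Player $i$ sees only $x^i$ and returns some $a^i\in\mathcal{A}_i$, and the predicate decides from the questions and answers whether the players win. Their best winning probability is $\val(G)$. In the repeated game $G^{\otimes n}$ the verifier draws $n$ independent question tuples. Every player sees all $n$ of their own questions at once, and all $n$ coordinates must be won.

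For two players, Raz~\cite{Raz98} proved that $\val(G)<1$ forces exponential decay, and Holenstein~\cite{Hol09} simplified the proof. For two-player projection games the rate depends on the value alone. Rao~\cite{Rao11} proved the bound $\exp(-\Omega(\eps^2n))$ at value $1-\eps$, and Raz~\cite{Raz11} showed that the square is necessary. Dinur and Steurer~\cite{DS14} proved the bound $\delta^{\Omega(n)}$ at small value $\delta$. Braverman and Garg~\cite{BG15} treated small values by information theory, and extended the result to general two-player games with a rate depending on the answer length.

For more players, the only general result was for a long time Verbitsky's theorem~\cite{Ver96} that the value tends to zero. Exponential decay was proved for connected games by Dinur, Harsha, Venkat, and Yuen~\cite{DHVY17}, for the GHZ game by Braverman, Khot, and Minzer~\cite{BKM23}, and for XOR games by Braverman and Minzer~\cite{BM26}. It has now been established for all games~\cite{Gem26}; see Mittal's exposition~\cite{Mit26}. The rate in that theorem depends on the game. For $k\ge4$ it must deteriorate with the number of questions, even if the answer sets and the gap $1-\val(G)$ are of constant size~\cite[Remark 1.2]{Mit26}.

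Our subject is the following class, introduced by Bhangale, Braverman, Khot, Liu, and Minzer~\cite{BBKLM24}.

\begin{definition}
A $k$-player game is a projection game if each question tuple $q$ comes with maps $\sigma^1_q,\ldots,\sigma^k_q$ from $\mathcal{A}_1,\ldots,\mathcal{A}_k$ to a common finite set of labels, and the players win on $q$ exactly when $\sigma^1_q(a^1)=\cdots=\sigma^k_q(a^k)$.
\end{definition}

The main theorem of~\cite{BBKLM24} states that a projection game of value $1-\eps$ satisfies $\val(G^{\otimes n})\le\exp(-\Omega_{\eps,G}(n))$. Its proof halves the exponent in each of a number of steps that depends on the question sets. We remove the dependence on $G$ and obtain a nearly optimal dependence on the other parameters. From here on, $O(\cdot)$ and $\Omega(\cdot)$ hide absolute constants only.

\begin{theorem}
\label{thm:main}
For all $k\ge2$ and $n\ge1$, every $k$-player projection game $G$ satisfies
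$$\val(G^{\otimes n})\le\val(G)^{\Omega\left(\frac{(1-\val(G))\,n}{k\log^7k}\right)}.$$
More precisely, the following hold, where $C$ is an absolute constant.
\begin{enumerate}
\item If $\val(G)=1-\eps$, then $\val(G^{\otimes n})\le\exp\Big(-\Omega\Big(\frac{\eps^2n}{k\log^2k\,(1+\eps\log^2k)}\Big)\Big)$.
\item If $\val(G)=\delta\le1/2$, then $\val(G^{\otimes n})\le\delta^{\Omega(n/(k\log^7k))}$.
\item If $\val(G)=\delta\le\exp(-Ck\log^2k)$, then $\val(G^{\otimes n})\le\delta^{\Omega(n/(k\log k))}$.
\end{enumerate}
\end{theorem}

When the gap is small, a separate argument removes the logarithms.

\begin{theorem}
\label{thm:sharp}
If a $k$-player projection game $G$ has value $1-\eps$ with $\eps\le k^{-5}$, then $\val(G^{\otimes n})\le\exp(-\Omega(\eps^2n/k))$ for all $n\ge1$.
\end{theorem}

The next theorem shows that the exponent in Theorem~\ref{thm:sharp} is optimal up to a constant, and that those in Theorem~\ref{thm:main} are optimal up to the powers of $\log k$.

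\begin{theorem}
\label{thm:lower}
For all $k\ge2$ and $m\ge3$ there are $k$-player projection games $G_1$ and $G_2$ with $\val(G_1)=1-\frac1{2m}$ and $\val(G_2)=\frac1m$ such that
$$\liminf_{n\to\infty}\val(G_1^{\otimes n})^{1/n}\ge\exp\Big(-O\Big(\frac1{km^2}\Big)\Big),\qquad\liminf_{n\to\infty}\val(G_2^{\otimes n})^{1/n}\ge m^{-1/k}.$$
\end{theorem}

The game $G_1$ spreads Raz's odd cycle example~\cite{Raz11} over $k$ players. For free games, a factor $1/k$ in the exponent was shown to be necessary by Chung, Wu, and Yuen~\cite{CWY14}. We do not know whether the logarithms in Theorem~\ref{thm:main} can be removed at all values.

\subsection{Proof outline}

We start with a strategy that wins $G^{\otimes n}$ with probability $e^{-cn}$ and build a strategy for $G$. As in~\cite{Raz98,Hol09}, we condition on winning, place the real question in a random coordinate, and let the players obtain information about the other coordinates by correlated sampling. This information must nearly determine the winning label, yet each player must be able to sample it. Both requirements are more costly when there are many players.

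\paragraph{A tree of players.} We put the players at the leaves of a binary tree. For each node $S$ we construct a variable $r_S$ which, together with the question tuple, determines the label up to entropy $O(|S|c)$. The players below $S$ sample $r_S$ given only the variable of the parent of $S$. Each level of the tree then contributes entropy $O(kc)$.

\paragraph{Lazy walks.} To make $r_S$ easy to sample, we add noise to the other coordinates. The noise is a walk inside the winning set, each step of which fixes the questions of one player. These steps are versions of the links of~\cite{BBKLM24}. As there, the projection property preserves the labels in the coordinates that do not move. We take just one step per player, and let each coordinate skip random dyadic blocks of steps. The chaining argument of the Rademacher--Menshov inequality then controls all players at once.

\paragraph{Small values.} When $kc$ is large we must bound the largest sampling cost among the players in $S$. For this we go through the coordinates in order, and in some of them we reveal only the question of the player whose cost is currently largest. The information leaked by these choices is bounded by another recursion on the tree.

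\paragraph{The sharp bound.} For Theorem~\ref{thm:sharp} we use a walk of about $k$ random steps in each coordinate, which may leave the winning set. It gives the optimal sampling error $O(\sqrt{kc})$. All the other errors are $O(k^6c)$, which is negligible when the gap is small.

\section{Preliminaries}

Let $\cQ$ be the support of $\mu$. We write $q|_i$ for the question of player $i$ in $q\in\cQ$, and set $q|_0=q$. A function on $\cQ$ is {\em $i$-local} if it depends only on $q|_i$. The conditional expectation $P_i$ given $q|_i$ is the orthogonal projection of $L^2(\mu)$ onto the $i$-local functions. If $\beta$ is a strategy for some set of players, then $\beta|_q$ is the tuple of their answers on $q$. Strategies may use shared randomness, since this does not change the value.

\subsection{Entropy and divergence}

Entropy $H$, mutual information $\MI$, and divergence $\KL$ use natural logarithms. We write $\KL(Y|X\,\|\,\rho_X)$ for the average over $X$ of the divergence of the conditional law of $Y$ from $\rho_X$. We freely use the chain rule, data processing, Pinsker's inequality, and the identity
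\begin{equation}
\label{eq:cond}
\KL(Y|X,X'\,\|\,\rho_X)=\KL(Y|X\,\|\,\rho_X)+\MI(Y;X'|X).
\end{equation}
Comparing $t\ln t-t+1$ with $(\sqrt t-1)^2$ gives the following standard fact.

\begin{fact}
\label{fact:hell}
For distributions $p,p'$ we have $\sum_x(\sqrt{p(x)}-\sqrt{p'(x)})^2\le\KL(p\|p')$. If $p\le Mp'$ pointwise, then the reverse inequality holds up to a factor $O(1+\ln M)$.
\end{fact}

We also need an inequality in the style of Han's~\cite{Han78}.

\begin{lemma}
\label{lem:split}
Let $Y=(Y_1,\ldots,Y_n)$ be random, let $B$ be a function of $Y$, and let $\rho$ be a distribution on one coordinate. Let $I$ be a random variable that determines a partition $[n]=A_1\cup\cdots\cup A_m$ and maps $\psi_1,\ldots,\psi_n$. Put $X=(I,\psi_1(Y_1),\ldots,\psi_n(Y_n))$. Then
$$H(B|X)\le\sum_{t=1}^m\Big(\KL(Y\|\rho^{\otimes n})+H(I)+H(B|X,Y_{[n]\setminus A_t})\Big).$$
\end{lemma}
\begin{proof}
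Let $\rho_X$ be $\rho^{\otimes n}$ conditioned on the observed values of the $\psi_\ell$. It is a product distribution, and we use the same symbol for its marginals. By~\eqref{eq:cond} and the chain rule,
\begin{align*}
H(B|X)\le\KL(Y|X,B\,\|\,\rho_X)&\le\sum_t\KL(Y_{A_t}|X,B,Y_{[n]\setminus A_t}\,\|\,\rho_X)\\
&=\sum_t\Big(\KL(Y_{A_t}|X,Y_{[n]\setminus A_t}\,\|\,\rho_X)+H(B|X,Y_{[n]\setminus A_t})\Big).
\end{align*}
Each divergence in the last line is at most $\KL(Y|I\,\|\,\rho^{\otimes n})\le\KL(Y\|\rho^{\otimes n})+H(I)$.
\end{proof}

\subsection{Correlated sampling}

We use the usual rejection sampling procedure~\cite{Hol09}. The second estimate below takes into account that the players may succeed even when their samples differ. We read $0/0$ as $0$.

\begin{lemma}
\label{lem:sample}
Let $S\subseteq[k]$. For each $r$ in a finite set, let $\beta_r$ be a random strategy for $S$, and let $w^i_r$, $i\in S$, be nonnegative $i$-local functions. There is a random strategy $\beta$ for $S$ with the following property. For $q\in\cQ$ and a set $\cO$ of answer tuples, put $m_r=\min_iw^i_r(q)$, $M_r=\max_iw^i_r(q)$, and $s_r=\Pr[\beta_r|_q\in\cO]$. Then
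\begin{equation}
\label{eq:sample1}
\Pr[\beta|_q\in\cO]\ge\frac{\sum_rm_rs_r}{\sum_rM_r}.
\end{equation}
If $\cO$ is a product set, then also
\begin{equation}
\label{eq:sample2}
\Pr[\beta|_q\in\cO]\ge\frac{\sum_rm_rs_r}{\sum_rm_rs_r+\sum_rM_r(1-s_r)}.
\end{equation}
\end{lemma}
\begin{proof}
The players share a sequence of independent triples $(r,y,\beta')$. Here $r$ is uniform, $y$ is uniform in an interval $[0,M]$ containing all the weights, and $\beta'$ is a sample of $\beta_r$. Player $i$ follows the strategy in the first triple with $y<w^i_r(q)$, and answers arbitrarily if there is none.

Call a triple good if $y<m_r$ and $\beta'|_q\in\cO$. Call it bad if $y<M_r$ and $\beta'|_q\notin\cO$. The right side of~\eqref{eq:sample1} is the probability that the first triple with $y<M_r$ is good, and in that case everybody follows it. The right side of~\eqref{eq:sample2} is the probability that a good triple precedes all bad ones. In that case each player follows some triple with $\beta'|_q\in\cO$, which suffices if $\cO$ is a product set.
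\end{proof}

\begin{lemma}
\label{lem:root}
Let $\pi$ be a distribution on pairs $(r,q)$ with marginal $\pi_{\cQ}$ on $\cQ$, and put $f_r(q)=\pi(r,q)/\mu(q)$. For $\beta_r$ and $w^i_r$ as above with $S=[k]$,
$$1-\val(G)\le\Pr_\pi[\beta_r\text{ loses on }q]+2\sum_r\E_\mu\max_i|w^i_r-f_r|+\sqrt{\KL(\pi_{\cQ}\|\mu)}.$$
\end{lemma}
\begin{proof}
Fix $q$ in the support of $\pi_{\cQ}$. Let $x$ be the probability, given $q$, that $\beta_r$ wins, and let $\xi=\frac{\mu(q)}{\pi_{\cQ}(q)}\sum_r\max_i|w^i_r(q)-f_r(q)|$. By~\eqref{eq:sample1}, $\beta$ wins on $q$ with probability at least $(x-\xi)/(1+\xi)\ge x-2\xi$. Average over $\pi_{\cQ}$ and apply Pinsker's inequality.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Adding a copy of a player, with the same question and the same projections, changes neither $\val(G)$ nor $\val(G^{\otimes n})$. So in this section we assume that $k=2^h$ with $h\ge1$.

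Fix $c>0$ and a deterministic strategy $(\alpha^1,\ldots,\alpha^k)$ for $G^{\otimes n}$ whose winning set $W\subseteq\cQ^n$ has measure at least $e^{-cn}$. For $x\in W$, let $D_\ell(x)$ be the common label of the players in coordinate $\ell$. Draw $Q$ from $\mu^{\otimes n}$ conditioned on $W$, and write $D_\ell=D_\ell(Q)$. Then $\KL(Q\|\mu^{\otimes n})\le cn$. The projection property gives the following.

\begin{fact}
\label{fact:proj}
For $x\in W$ and any player $i$, the label $D_\ell(x)$ is determined by $x_\ell$ and $(x_1|_i,\ldots,x_n|_i)$.
\end{fact}

\subsection{The tree of players}

A {\em node} is a dyadic interval of $[k]$. The nodes form a binary tree with root $[k]$ and leaves $\{i\}$. The left and right children of a node $T$ are denoted by $T_0$ and $T_1$. The next lemma collects everything that we need from the repeated game.

\begin{lemma}
\label{lem:tree}
There is a finitely supported distribution $\pi$ on tuples $(q,d,(r_S)_S)$, where $q\in\cQ$, $d$ is a label, and $S$ ranges over the nodes, with the following properties. Write $\bar r_S=(r_T,r_S)$ if $S$ has parent $T$, and $\bar r_{[k]}=r_{[k]}$. Put $f_{S,r}(q)=\pi(\bar r_S=r,\,q)/\mu(q)$.
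\begin{enumerate}
\item[(a)] $\KL(\pi_{\cQ}\|\mu)\le c$.
\item[(b)] For each $i$, the pair $(r_{\{i\}},q|_i)$ determines an answer $a^i$ with $\sigma^i_q(a^i)=d$.
\item[(c)] For each $S$, $H(d|r_S,q)=O(|S|c)$.
\item[(d)] For each $S$ there are nonnegative $i$-local functions $g^i_{S,r}$, $i\in S$, with
$$\sum_r\E_\mu\max_{i\in S}\big(g^i_{S,r}-\sqrt{f_{S,r}}\big)^2=O(h^2|S|c).$$
\item[(e)] Suppose that $c\ge k^{-2}$. There is $\lambda=O(h^2)$ such that for each $S$ there are nonnegative $i$-local functions $w^i_{S,r}$, $i\in S$, with $\sum_r\E_\mu w^i_{S,r}\le2$ and
$$\E_\pi\bigg(\max_{i\in S}\ln\frac{f_{S,\bar r_S}(q)}{w^i_{S,\bar r_S}(q)}-\lambda\bigg)_+=O(|S|c).$$
\end{enumerate}
\end{lemma}

We prove the lemma in the next three subsections, and deduce the theorem in Section~\ref{sec:finish}.

\subsection{The lazy walks}

Set $\gamma=1/(h+1)$. For each node $S$ we define a random subset of $S$, called an {\em $S$-word}. An $\{i\}$-word is always $\{i\}$. For an internal node $T$, a $T$-word is empty with probability $\gamma$, and is otherwise the union of an independent $T_0$-word and $T_1$-word.

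The {\em $S$-walk} from $q\in\cQ$ draws an $S$-word. For each $i$ in the word, in increasing order, it resamples the current tuple from $\mu$ conditioned on the question of player $i$. The walk preserves $\mu$, and it acts on densities by the operator $M_S$ given by
$$M_{\{i\}}=P_i,\qquad M_T=\gamma\,\mathrm{Id}+(1-\gamma)M_{T_1}M_{T_0}.$$

\begin{claim}
\label{clm:max}
For every node $S$ and every nonnegative $g\in L^2(\mu)$, there are nonnegative $i$-local functions $g^i$, $i\in S$, such that
$$\E_\mu\max_{i\in S}(g^i-g)^2\le e(h+1)^2\big(\|g\|^2-\|M_Sg\|^2\big).$$
\end{claim}
\begin{proof}
Define $g_N$ for the nodes $N\subseteq S$ by $g_S=g$, $g_{T_0}=g_T$, and $g_{T_1}=M_{T_0}g_T$. Put $g^i=P_ig_{\{i\}}$. Write $u_N=M_Ng_N-g_N$ and $L_N=\|g_N\|^2-\|M_Ng_N\|^2$.

At a leaf, $L_N=\|u_N\|^2$. At an internal node $T$, apply the identity
$$\|\gamma x+(1-\gamma)y\|^2=\gamma\|x\|^2+(1-\gamma)\|y\|^2-\gamma(1-\gamma)\|x-y\|^2$$
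with $x=g_T$ and $y=M_{T_1}M_{T_0}g_T$. Since $u_T=(1-\gamma)(y-x)$, we get
$$L_T\ge(1-\gamma)(L_{T_0}+L_{T_1})+\gamma\|u_T\|^2.$$
By induction, $L_S\ge\gamma(1-\gamma)^h\sum_{N\subseteq S}\|u_N\|^2$, and $(1-\gamma)^h\ge1/e$.

The difference $g^i-g$ is the sum of $u_{\{i\}}$ and of the $u_N$ over the left siblings $N$ of the nodes below $S$ on the path to $\{i\}$. There are at most $h+1$ terms. Hence $\max_i(g^i-g)^2\le(h+1)\sum_{N\subseteq S}u_N^2$ pointwise, and the claim follows.
\end{proof}

We next run these walks inside $W$. Let $U_1,\ldots,U_n$ be independent fair bits, independent of $Q$. Coordinate $\ell$ is {\em frozen} if $U_\ell=1$. For each node $S$, independently given $(Q,U)$, we sample $Z^S\in W$ as follows.
\begin{enumerate}
\item Give every frozen coordinate the empty word, and every other coordinate an independent $S$-word. Start from $x=Q$.
\item For each $i\in S$ in increasing order, let $\psi(x)$ record $x_\ell|_i$ in the coordinates whose word contains $i$, and $x_\ell$ in the others. Resample $x$ from the law of $Q$ conditioned on the value of $\psi$.
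\item Let $Z^S$ be the final $x$.
\end{enumerate}
The step for $i$ preserves the frozen coordinates and all the questions of player $i$. So Fact~\ref{fact:proj} gives
\begin{equation}
\label{eq:frozen}
D_\ell(Z^S)=D_\ell\quad\text{whenever }U_\ell=1.
\end{equation}

For a family $F$ of nodes, let $Y^F_\ell=(Q_\ell,U_\ell,(Z^N_\ell)_{N\in F})$. We compare it with the following distribution $\rho$ on $(q,u,(z^N)_{N\in F})$. Draw $q\sim\mu$ and a fair bit $u$. If $u=1$, all the $z^N$ equal $q$. Otherwise they are the endpoints of independent $N$-walks from $q$.

\begin{claim}
\label{clm:close}
$\KL(Y^F\|\rho^{\otimes n})\le\big(1+\sum_{N\in F}|N|\big)cn$.
\end{claim}
\begin{proof}
Running the same procedure with $\mu^{\otimes n}$ in place of the law of $Q$ produces $\rho^{\otimes n}$. We compare the two procedures by the chain rule, conditioned on $U$ and all the words. The starting point contributes at most $cn$. Each step preserves the law of $Q$, so it contributes $\KL(Q|\psi(Q)\,\|\,\mu^{\otimes n}(\cdot|\psi))\le cn$.
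\end{proof}

\subsection{Forgetting one coordinate at a time}

Let $F(S)$ consist of $S$ and its children, if it has any. Going down from the root, give each node a color $\col(S)\in\{1,2,3\}$ so that the members of each $F(S)$ have distinct colors. Give each coordinate $\ell$ a {\em type} $\tau_\ell$, chosen uniformly and independently of everything else from the eight symbols
$$\tques,\qquad\tlab,\qquad\twalk_a,\qquad\tgreedy_a\qquad(a\in\{1,2,3\}).$$
We will shortly define {\em selections} $I^N_\ell\in N\cup\{0\}$. Given these, the {\em view} of $S$ in coordinate $\ell$ is
$$V^S_\ell=\begin{cases}
(Q_\ell,U_\ell),\text{ together with $D_\ell$ if $U_\ell=1$},&\text{if }\tau_\ell=\tlab,\\
Z^N_\ell,&\text{if }\tau_\ell=\twalk_{\col(N)}\text{ for some }N\in F(S),\\
(I^N_\ell,\,Q_\ell|_{I^N_\ell}),&\text{if }\tau_\ell=\tgreedy_{\col(N)}\text{ for some }N\in F(S),\\
Q_\ell,&\text{otherwise.}
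\end{cases}$$
Put
$$R^S_j=\big(\tau_{<j},\,V^S_{<j},\,Y^{F(S)}_{>j}\big).$$
Let $\bar R^S_j=(R^T_j,R^S_j)$ if $S$ has parent $T$, and let $\bar R^{[k]}_j=R^{[k]}_j$.

The selections are defined by induction on $j$, for all nodes at once. Once they are defined in the coordinates before $j$, so is $\bar R^S_j$. When $(\bar R^S_j,Q_j)=(r,q)$, set
$$\iota^S_j=\max_{i\in S}\ \ln\frac{\Pr\big[Q_j=q\;\big|\;\bar R^S_j=r,\ Q_j|_i=q|_i\big]}{\mu\big(q\;\big|\;q|_i\big)}.$$
If $\tau_j=\tgreedy_{\col(S)}$ and $\iota^S_j>\lambda$, let $I^S_j$ be the least $i$ that attains the maximum. Otherwise let $I^S_j=0$. The threshold is $\lambda=10C_0h^2$ if $c\ge k^{-2}$, where $C_0$ is the absolute constant in~\eqref{eq:budget} below. If $c<k^{-2}$ we take $\lambda=\infty$, so that all selections are zero.

\subsubsection{The gain in one coordinate}

Fix a node $S$. Let $\cN$ be either $\{S\}$ or the pair consisting of $S$ and its parent, and let $F=\bigcup_{N\in\cN}F(N)$. Note that $\sum_{N\in F}|N|\le5|S|$. We abbreviate
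$$Y=Y^F,\qquad I=(I^N)_{N\in F},\qquad V=(V^N)_{N\in\cN},\qquad R_j=(R^N_j)_{N\in\cN}.$$
Once $\tau_\ell$ and $I_\ell$ are fixed, the view $V_\ell$ without its label is a fixed function of $Y_\ell$. Let $C_\ell$ be the level set of this function that contains $Y_\ell$. Let $B$ be the list of labels that appear in $V$, which are the $D_\ell$ with $\tau_\ell=\tlab$ and $U_\ell=1$. Given $\tau$, the variables $V$ and $(I,C,B)$ determine each other.

For a type $t$, condition on $\tau_j=t$ and define the {\em gain}
\begin{align*}
\Gamma_j(t)&=H(V_j|R_j)-H(Y_j|R_j)+\E\ln\frac{\rho(C_j)}{\rho(Y_j)}\\
&=H(V_j|Y_j,R_j)+\KL\big(Y_j|V_j,R_j\,\|\,\rho(\cdot|C_j)\big).
\end{align*}
The second expression shows that $\Gamma_j(t)\ge0$. The type $\tau_j$ is independent of $(R_j,Y_j,D_j)$, so the conditioning does not change their law. Therefore, with $a=\col(S)$,
\begin{align}
\Gamma_j(\tques)&=\KL\big(Y_j|Q_j,R_j\,\|\,\rho(\cdot|q=Q_j)\big),\label{eq:gq}\\
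\Gamma_j(\twalk_a)&=\KL\big(Y_j|Z^S_j,R_j\,\|\,\rho(\cdot|z^S=Z^S_j)\big),\label{eq:gw}\\
\Gamma_j(\tlab)&\ge\tfrac12H(D_j|Q_j,R_j,U_j=1).\label{eq:gl}
\end{align}
In~\eqref{eq:gw} we used that $S$ and its parent both have the view $Z^S_j$. For~\eqref{eq:gl}, use the first expression for the gain: the left side minus the right side is $\KL(Y_j|Q_j,U_j,R_j\,\|\,\rho(\cdot|C_j))$. Finally, if $\cN$ is chosen so that $R_j=\bar R^S_j$, then
\begin{equation}
\label{eq:gg}
\Gamma_j(\tgreedy_a)\ge\E\big[\iota^S_j\,\mathbf{1}(\iota^S_j>\lambda)\big].
\end{equation}
Indeed, on this type $I^S_j$ is a function of $(R_j,Q_j)$. So for a pair $(r,q)$ that selects $i\in S\cup\{0\}$,
$$\Pr\big[Q_j=q\;\big|\;R_j=r,\ I^S_j=i,\ Q_j|_i=q|_i\big]\ge\Pr\big[Q_j=q\;\big|\;R_j=r,\ Q_j|_i=q|_i\big].$$
Now~\eqref{eq:gg} follows from the second expression for the gain, after projecting $Y_j$ to $Q_j$.

\subsubsection{The total gain}

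\begin{claim}
\label{clm:total}
For every $S$ and either choice of $\cN$, we have $\sum_{j,t}\Gamma_j(t)=O(|S|cn)$.
\end{claim}
\begin{proof}
We have
$$H(V_j|R_j,\tau_j)-H(Y_j|R_j)=H(V_{\le j},Y_{>j}|\tau)-H(V_{<j},Y_{\ge j}|\tau),$$
so the sum over $j$ telescopes. Also $H(C|I,\tau)\le-\E\sum_\ell\ln\rho(C_\ell)$, because entropy is at most cross-entropy. Hence
\begin{equation}
\label{eq:tel}
\begin{split}
\frac18\sum_{j,t}\Gamma_j(t)&=\KL(Y\|\rho^{\otimes n})+H(V|\tau)+\E\sum_\ell\ln\rho(C_\ell)\\
&\le\KL(Y\|\rho^{\otimes n})+H(I)+H(B|I,C,\tau).
\end{split}
\end{equation}
The first term is $O(|S|cn)$ by Claim~\ref{clm:close}. We bound the other two in terms of $m_N$, the expected number of nonzero entries of $I^N$.

\emph{The entropy of the selections.} Fix a node $N$. For a node $L\subseteq N$, let $I[L]$ be $I^N$ with every entry outside $L$ replaced by $0$. Let $m[L]$ be its expected number of nonzero entries. Then
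\begin{equation}
\label{eq:leak}
H(I[L])\le3h\,m[L]+2cn.
\end{equation}
This is trivial if $c<k^{-2}$. Otherwise, bound the entropy of each entry by its cross-entropy with the distribution that gives mass $k^{-3}$ to each $i\in[k]$ and mass $1-k^{-2}$ to $0$. In particular, $H(I)=O(cn+h\sum_{N\in F}m_N)$.

\emph{The labels under the selections of one node.} Keep $N$ fixed. Let $B^*$ list all the $D_\ell$ with $\tau_\ell=\tlab$. Let $Q[L]$ be the sequence with entries $Q_\ell|_{I[L]_\ell}$, and put
$$\eta(L)=H\big(B^*\,\big|\,I[L],Q[L],\tau\big).$$
Selections vanish in coordinates of type $\tlab$, so $\eta(\{i\})=0$ by Fact~\ref{fact:proj}. For an internal node $L$, let $A_0=\{\ell:I^N_\ell\in L_0\}$ and $A_1=[n]\setminus A_0$. For $b=0,1$, the triple $(I[L],Q[L],Q_{[n]\setminus A_b})$ determines $(I[L_b],Q[L_b])$. Lemma~\ref{lem:split}, applied to $Q$ and $\mu$ for each value of $\tau$, therefore gives
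$$\eta(L)\le\eta(L_0)+\eta(L_1)+2cn+2H(I[L]).$$
We have $\sum_{L\subseteq N}m[L]\le(h+1)m_N$. Summing over the tree and using~\eqref{eq:leak}, we obtain
\begin{equation}
\label{eq:eta}
\eta(N)=O(|N|cn+h^2m_N).
\end{equation}

\emph{The labels under all the views.} Conditioning reduces entropy, so it suffices to bound $H(B|I,C,\tau)$ when $\cN=\{S\}$. For each value of $\tau$, apply Lemma~\ref{lem:split} to $Y$ and $\rho$, with the coordinates partitioned into eight sets $A_t$ by type. Consider the term $H(B|I,C,\tau,Y_{[n]\setminus A_t})$. The conditioning always determines $U_\ell$ in the coordinates of type $\tlab$. If $t=\twalk_{\col(N)}$ with $N\in F(S)$, it also determines all of $Z^N$, and the term vanishes by~\eqref{eq:frozen}. If $t=\tgreedy_{\col(N)}$ with $N\in F(S)$, it determines $I[N]$ and $Q[N]$, and the term is at most $\eta(N)$. For every other $t$ it determines $Q$, and the term vanishes.

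Substituting these bounds into~\eqref{eq:tel} gives
\begin{equation}
\label{eq:budget}
\sum_{j,t}\Gamma_j(t)\le C_0\Big(|S|cn+h^2\sum_{N\in F}m_N\Big),
\end{equation}
where $C_0$ is an absolute constant that does not depend on the value of $\lambda$.

\emph{The number of selections.} Let $m^*=\max_Nm_N/|N|$. It remains to show that $h^2m^*\le cn$. This is clear if $\lambda=\infty$. Otherwise, apply~\eqref{eq:gg} and~\eqref{eq:budget} to a node $S$ that attains the maximum, with $R_j=\bar R^S_j$. We get
$$\lambda m^*|S|\le\sum_{j,t}\Gamma_j(t)\le C_0|S|(cn+5h^2m^*).$$
Since $\lambda=10C_0h^2$, this gives $5h^2m^*\le cn$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:tree}}

Let $J$ be a uniformly random coordinate, and put $q=Q_J$, $d=D_J$, and $r_S=(J,R^S_J)$. Let $\nu$ denote the law of this experiment, and let $\pi$ be its law conditioned on $U_J=1$. This event has probability $1/2$ and is independent of $(J,Q)$.

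Part (a) follows from convexity and $\sum_j\KL(Q_j\|\mu)\le\KL(Q\|\mu^{\otimes n})$. For (b), every view $V^{\{i\}}_\ell$ determines $Q_\ell|_i$. Thus $(r_{\{i\}},q|_i)$ determines all the questions of player $i$, and we let $a^i$ be the answer of $\alpha^i$ in coordinate $J$. Part (c) follows from~\eqref{eq:gl} and Claim~\ref{clm:total} with $\cN=\{S\}$.

For the other two parts, take $R_j=\bar R^S_j$, and write $r=\bar r_S$, $u=U_J$, and $z=Z^S_J$. Define
$$\phi=\sqrt{\frac{\nu(r,q,u,z)}{\rho(q,u,z)}},\qquad\phi_1(r,q)=\sqrt{\frac{\nu(r,q)}{\mu(q)}},\qquad\phi_2(r,z)=\sqrt{\frac{\nu(r,z)}{\mu(z)}}.$$
By~\eqref{eq:gq}, \eqref{eq:gw}, Claim~\ref{clm:total}, and Fact~\ref{fact:hell}, there is $\kappa=O(|S|c)$ such that
$$\sum_r\E_\rho(\phi-\phi_1)^2\le\kappa,\qquad\sum_r\E_\rho(\phi-\phi_2)^2\le\kappa.$$
Put $g_r=\sqrt{f_{S,r}}$. When $u=1$ we have $\phi=g_r(q)$, so $\sum_r\|g_r-\phi_1(r,\cdot)\|^2\le2\kappa$. We also have $\sum_r\E_\rho[(\phi_1-\phi_2)^2\mid u=0]\le8\kappa$. Since $\sum_r\|g_r\|^2=\sum_r\|\phi_2(r,\cdot)\|^2=1$, the triangle inequality gives
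$$2-2\sum_r\langle M_Sg_r,\phi_2(r,\cdot)\rangle=\sum_r\E_\rho\big[(g_r(q)-\phi_2(r,z))^2\,\big|\,u=0\big]\le18\kappa.$$
Using $\|x\|^2\ge2\langle x,y\rangle-\|y\|^2$, we conclude that $\sum_r(\|g_r\|^2-\|M_Sg_r\|^2)\le18\kappa$. Claim~\ref{clm:max}, applied to each $g_r$, proves (d).

For (e), let $w^i_{S,r}=2P_i(\phi_1(r,\cdot)^2)$. Then $\sum_r\E_\mu w^i_{S,r}\le2$. As $\pi\le2\nu$, we have $f_{S,r}\le2\phi_1(r,\cdot)^2$, so the maximum in (e) is at most $\iota^S_J$. Finally,
$$\E_\pi(\iota^S_J-\lambda)_+\le2\E_\nu(\iota^S_J-\lambda)_+=O(|S|c)$$
by~\eqref{eq:gg} and Claim~\ref{clm:total}.\qed

\subsection{Finishing the proof}
\label{sec:finish}

For each node $S$ and each value $r$ of $r_S$, we construct a random strategy $\beta_{S,r}$ for the players in $S$. Let $s_S(r,q,d)$ be the probability that all their answers on $q$ project to $d$. We regard $s_S=s_S(r_S,q,d)$ as a random variable under $\pi$.

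At the leaves we use Lemma~\ref{lem:tree}(b), so $s_{\{i\}}=1$. Let $T$ be an internal node and let $r$ be a value of $r_T$. In $\beta_{T,r}$ the two children of $T$ act independently. A child $S$ combines the strategies $\beta_{S,r'}$ by Lemma~\ref{lem:sample}, according to one of two rules:
\begin{itemize}
\item the {\em first rule} uses the weights $(g^i_{S,(r,r')})^2$;
\item the {\em second rule}, available when $c\ge k^{-2}$, uses the weights $w^i_{S,(r,r')}$.
\end{itemize}
The choice of rule is specified later. For $v=(r,q,d)$, let $t_1(v)$ and $t_2(v)$ be the probabilities, under the two rules, that all the answers of $S$ on $q$ project to $d$. Let $p_v$ be the law of $r_S$ given $(r_T,q,d)=v$, and define
$$x(v)=\E[1-s_S\mid v],\qquad y(v)=\E[-\ln s_S\mid v].$$
Multiplying all the weights at $q$ by one number does not affect the bounds of Lemma~\ref{lem:sample}. So we rescale them, and put
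\begin{gather*}
\hat g^i(r')=g^i_{S,(r,r')}(q)\sqrt{\frac{\mu(q)}{\pi(r_T=r,\,q)}},\\
\Delta(r')=\max_{i\in S}\big|\hat g^i(r')-\sqrt{p_v(r')}\big|,\qquad b(v)=\sum_{r'}\Delta(r')^2.
\end{gather*}
Lemma~\ref{lem:tree}(d) compares $\hat g^i$ with the square root of the law of $r_S$ given $(r_T,q)$. By Fact~\ref{fact:hell}, the expected squared distance of the latter from $\sqrt{p_v}$ is at most $\MI(r_S;d|r_T,q)\le H(d|r_T,q)$. With Lemma~\ref{lem:tree}(c), this gives
\begin{equation}
\label{eq:b}
\E b=O(h^2|S|c).
\end{equation}

\begin{claim}
\label{clm:first}
For every $v$, we have $\sqrt{1-t_1}\le\sqrt x+2\sqrt b$. If $\sqrt b\le1/(20h)$, then also $-\ln t_1\le(1+O(1/h))\,y+O(hb)$.
\end{claim}
\begin{proof}
For the first bound we may assume that $\sqrt x+2\sqrt b<1$. Use~\eqref{eq:sample2}. By the triangle inequality, its denominator is at least $\sum_{r'}\min_i\hat g^i(r')^2\ge(1-\sqrt b)^2$, and the second sum in the denominator is at most $(\sqrt x+\sqrt b)^2$. Thus
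$$\sqrt{1-t_1}\le\frac{\sqrt x+\sqrt b}{1-\sqrt b}\le\sqrt x+2\sqrt b.$$

For the second bound, suppose first that $y\le1$. Jensen's inequality gives $x\le-\ln(1-x)\le y$, so $x\le1-1/e$ and $\sqrt x+2\sqrt b\le0.9$. The first bound then yields
$$-\ln t_1\le-\ln(1-x)+O(\sqrt{xb}+b)\le y+y/h+O(hb).$$
Now suppose that $y>1$. Put $m(r')=(\sqrt{p_v(r')}-\Delta(r'))_+^2$. This is at most $p_v(r')$ and at most $\min_i\hat g^i(r')^2$, and its total mass $\bar m$ is at least $(1-\sqrt b)^2$. By Jensen's inequality, $\sum_{r'}m(r')s_S(r',q,d)\ge\bar m\,e^{-y/\bar m}$. The denominator of~\eqref{eq:sample1} is at most $(1+\sqrt b)^2$. Hence
$$-\ln t_1\le2\ln\frac{1+\sqrt b}{1-\sqrt b}+\frac y{(1-\sqrt b)^2}\le(1+O(1/h))\,y,$$
as required.
\end{proof}

\begin{claim}
\label{clm:second}
If $c\ge k^{-2}$, then $-\ln t_2(v)\le y(v)+O(h^2)+\zeta(v)$, where $\zeta\ge0$ and $\E\zeta=O(|S|c)$.
\end{claim}
\begin{proof}
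Let $A=\sum_{r'}\sum_{i\in S}w^i_{S,(r,r')}(q)$ and $X=A\mu(q)/\pi(r_T=r,\,q)$, so that $\E X\le2|S|$. By~\eqref{eq:sample1} and Jensen's inequality,
\begin{align*}
-\ln t_2&\le y+\E_{r'\sim p_v}\ln\frac{p_v(r')\,A}{\min_iw^i_{S,(r,r')}(q)}\\
&\le y+\E_{r'\sim p_v}\max_{i\in S}\ln\frac{f_{S,(r,r')}(q)}{w^i_{S,(r,r')}(q)}+\ln\frac1{\pi(d\mid r_T=r,\,q)}+\ln X.
\end{align*}
Now use parts (e) and (c) of Lemma~\ref{lem:tree}, together with $\ln X\le2\ln k+X/k^2\le2h+cX$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}.} We may assume that $0<\val(G)<1$. Put $c_0=-\frac1n\ln\val(G^{\otimes n})>0$.

\emph{Part 1.} Take $c=c_0$ and use the first rule everywhere. Let $E_m=\sum_{|S|=2^m}\E[1-s_S]$, so that $E_0=0$. A union bound over the two children, Claim~\ref{clm:first}, Minkowski's inequality, and~\eqref{eq:b} give
$$\sqrt{E_{m+1}}\le\sqrt{E_m}+O(h\sqrt{kc}).$$
Hence $E_h=O(h^4kc)$. Apply Lemma~\ref{lem:root} with the strategies $\beta_{[k],r}$ and the weights $(g^i_{[k],r})^2$. Its middle term is $O(h\sqrt{kc}+h^2kc)$ by Lemma~\ref{lem:tree}(d) and Cauchy--Schwarz. So
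$$\eps=O\big(h\sqrt{kc}+h^4kc\big).$$
That is, $c_0=\Omega(\min\{\eps^2/(kh^2),\ \eps/(kh^4)\})$, which proves Part 1.

\emph{Part 2.} Take $c=\max\{c_0,k^{-2}\}$. Since $\delta\le1/2$, Part 1 shows that $c_0=\Omega(1/(kh^4))$, and so $c=O(c_0)$. Let each child use the second rule with probability $k^{-2}$ and the first rule otherwise. Its success probability $t$ satisfies both $-\ln t\le-\ln t_1+2c$ and $-\ln t\le-\ln t_2+2h$.

We apply Claim~\ref{clm:first} when $\sqrt b\le1/(20h)$, and Claim~\ref{clm:second} otherwise. By~\eqref{eq:b} and Markov's inequality, the latter case has probability $O(h^4|S|c)$. Writing $L_S=\E[-\ln s_S]$, we get $\E[-\ln t]\le(1+O(1/h))L_S+O(h^6|S|c)$. The children act independently, so
$$L_T\le(1+O(1/h))(L_{T_0}+L_{T_1})+O(h^6|T|c).$$
Iterating over the $h$ levels gives $L_{[k]}=O(h^7kc)$.

Finally, combine the strategies $\beta_{[k],r}$ using the weights $w^i_{[k],r}$, and let $t(q)$ be the probability of winning on $q$. The strategy $\beta_{[k],r}$ wins on $q$ with probability at least $s_{[k]}(r,q,d)$, for every $d$. Repeat the calculation of Claim~\ref{clm:second} with no parent variable and with the law of $r_{[k]}$ given $q$ in place of $p_v$. The term involving the probability of $d$ is then absent, and we get $\E_\pi[-\ln t(q)]\le L_{[k]}+O(h^2+kc)$. By Jensen's inequality,
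\begin{equation}
\label{eq:final}
\ln\frac1\delta\le-\ln\E_\mu t\le\E_\pi[-\ln t(q)]+\KL(\pi_{\cQ}\|\mu)\le L_{[k]}+O(h^2+kc).
\end{equation}
As $h^2=O(h^6kc_0)$, this gives $\ln(1/\delta)=O(h^7kc_0)$, which proves Part 2.

\emph{Part 3.} Take $c$ as in Part 2 and use the second rule everywhere. Claim~\ref{clm:second} gives $L_T\le L_{T_0}+L_{T_1}+O(h^2+|T|c)$. By~\eqref{eq:final}, $\ln(1/\delta)=O(kh^2+hkc_0)$. If the constant $C$ is large enough, the first term is at most half of the left side, and so $c_0=\Omega(\ln(1/\delta)/(kh))$.

The first bound in the theorem follows from Part 2 if $\val(G)\le1/2$. Otherwise it follows from Part 1, since then $-\ln\val(G)\le2\eps$.\qed

\section{Proof of Theorem~\ref{thm:sharp}}

Let $k\ge2$ be arbitrary, let $\val(G)=1-\eps>0$, and write $\val(G^{\otimes n})=e^{-cn}$. We will show that
\begin{equation}
\label{eq:goal}
\eps=O\big(\sqrt{kc}+k^6c\big).
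\end{equation}
Then $c=\Omega(\min\{\eps^2/k,\ \eps/k^6\})$, which proves the theorem.

Both $\eps$ and $c$ are continuous in $\mu$, so we may assume that $\mu$ is rational. After splitting each question tuple into several copies, we may assume that $\mu$ is uniform on $\cQ$. The copies keep their questions and projections, and Lemmas~\ref{lem:sample} and~\ref{lem:root} are unaffected. In this section, norms and inner products on $\cQ$ refer to counting measure.

\subsection{A walk of random length}

Let $\theta=(\theta_1,\ldots,\theta_k)$ be permutations of $\cQ$ with $\theta_i(q)|_i=q|_i$. Consider the walk that repeatedly picks a uniform $i\in\{0,1,\ldots,k\}$, stops if $i=0$, and applies $\theta_i$ otherwise. Let $K(q,z)=K_\theta(q,z)$ be the probability that the walk from $q$ stops at $z$. This matrix is doubly stochastic, and $K(q,q)\ge1/(k+1)$.

\begin{claim}
\label{clm:walk}
Let $p,p^1,\ldots,p^k$ be distributions on $\cQ$, where $p^i$ is $i$-local and its support contains that of $p$. Put
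$$g=\sqrt p,\qquad\Delta=\max_i|g\circ\theta_i-g|,\qquad\Gamma=\sum_{i=1}^k\big(\KL(p\|p^i)-\KL(pK\|p^iK)\big).$$
Then $\|\Delta\|^2=O(k\Gamma)$, $H(pK)-H(p)=O(k^4\Gamma)$, and $\langle g,\Delta\rangle=O(\sqrt\Gamma+k^2\Gamma)$.
\end{claim}
\begin{proof}
Let $\Gamma_i$ be the $i$th term of $\Gamma$. Put $g_i=\sqrt{p^i}$ and $\phi_i=\sqrt{pK/p^iK}$. By the chain rule, $\Gamma_i$ is the divergence of the distribution $p(q)K(q,z)$ from the distribution $p^i(q)K(q,z)\phi_i(z)^2$. Let $v_i(q)$ and $\mathrm{Var}_i(q)$ be the mean and variance of $\phi_i(z)$ for $z\sim K(q,\cdot)$. Fact~\ref{fact:hell} gives
\begin{equation}
\label{eq:post}
\Gamma_i\ge\sum_{q,z}K(q,z)\big(g(q)-g_i(q)\phi_i(z)\big)^2=\|g-g_iv_i\|^2+\sum_qp^i(q)\mathrm{Var}_i(q).
\end{equation}
Follow the walk from $q$. Record the value of $v_i$ at its position while it runs, and the value of $\phi_i$ once it has stopped. This is a bounded martingale, so $\mathrm{Var}_i(q)$ is the expected sum of its squared increments. The expected number of times that the walk applies $\theta_i$ at $y$ equals the probability $K(q,y)$ that it stops at $y$. Keeping only these increments in~\eqref{eq:post}, we get
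\begin{equation}
\label{eq:var}
\sum_y(p^iK)(y)\big(v_i(\theta_i(y))-v_i(y)\big)^2\le\Gamma_i.
\end{equation}
Since $g_i\circ\theta_i=g_i$, \eqref{eq:post} also lets us write
\begin{equation}
\label{eq:dec}
g\circ\theta_i-g=a_i+g_i\cdot(v_i\circ\theta_i-v_i),\qquad\|a_i\|^2\le4\Gamma_i.
\end{equation}
We have $p^i\le(k+1)p^iK$. So~\eqref{eq:var} and~\eqref{eq:dec} give $\sum_i\|g\circ\theta_i-g\|^2=O(k\Gamma)$, which proves the first bound.

Let $\omega$ be the sequence of moves made by the walk. A given sequence has probability $(k+1)^{-|\omega|-1}$. Let $p_\omega$ be the image of $p$ under these moves, and put $g_\omega=\sqrt{p_\omega}$. By the triangle inequality, $\|g_\omega-g\|^2\le|\omega|\sum_t\|g\circ\theta_{\omega_t}-g\|^2$. Given $|\omega|$ the moves are uniform, and $\E|\omega|^s=O(k^s)$ for $s=1,2,3$. Therefore
\begin{equation}
\label{eq:mom}
\|\sqrt{pK}-g\|^2\le\E\|g_\omega-g\|^2=O(k^2\Gamma),\qquad\E\big[|\omega|\,\|g_\omega-g\|^2\big]=O(k^3\Gamma),
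\end{equation}
where the first inequality is by convexity. Since $p_\omega\le(k+1)^{|\omega|+1}pK$, Fact~\ref{fact:hell} and~\eqref{eq:mom} give
$$H(pK)-H(p)=\E\KL(p_\omega\|pK)\le O(\log k)\,\E\big[(|\omega|+1)\|g_\omega-\sqrt{pK}\|^2\big]=O(k^4\Gamma).$$

For the third bound, call a point exceptional if $pK<p/2$ there, or if $g_i\phi_i>2g$ there for some $i$. By~\eqref{eq:mom}, and by the terms $z=q$ in~\eqref{eq:post}, the exceptional points have $p$-measure $O(k^2\Gamma)$. By Cauchy--Schwarz and the first bound, they contribute $O(k^2\Gamma)$ to $\langle g,\Delta\rangle$. At the other points of the support of $p$, we have $p^i/p^iK=g_i^2\phi_i^2/pK\le8$. By~\eqref{eq:var} and~\eqref{eq:dec}, the sum of $\Delta^2$ over these points is $O(\Gamma)$. So they contribute $O(\sqrt\Gamma)$.
\end{proof}

\subsection{Finishing the proof}

Fix an optimal deterministic strategy for $G^{\otimes n}$, with winning set $W$, and let $A^i_\ell$ be the answer of player $i$ in coordinate $\ell$. We consider $k+1$ experiments. In $\mathbf{P}$, we draw $Q$ from $\mu^{\otimes n}$ conditioned on $W$, and $D_\ell$ is the common label. In $\mathbf{P}^i$, we draw $Q$ from $\mu^{\otimes n}$ and put $D_\ell=\sigma^i_{Q_\ell}(A^i_\ell)$. In every experiment, independently for each $\ell$, we also draw a uniformly random tuple $\theta^\ell$ of permutations as above, and then $Z_\ell\sim K_{\theta^\ell}(Q_\ell,\cdot)$. We have $\KL(\mathbf{P}\|\mathbf{P}^i)=cn$. Expectations and entropies below refer to $\mathbf{P}$.

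Let $R_j=(\theta^{<j},Z_{<j},Q_{>j},D_{>j})$. Let $p$ and $p^i$ be the laws of $Q_j$ given $R_j$ under $\mathbf{P}$ and $\mathbf{P}^i$. Under $\mathbf{P}^i$, the pair $(R_j,A^i_j)$ is independent of $Q_j$ given $Q_j|_i$. In particular, $p^i$ is $i$-local.

Consider the divergence between $\mathbf{P}$ and $\mathbf{P}^i$ on the state $(R_j,Q_j,D_j)$. The next state is $(R_j,\theta^j,Z_j)$, and in passing to it the divergence drops by
$$\KL\big(D_j|R_j,Q_j\,\|\,\mathbf{P}^i(\cdot|R_j,Q_j)\big)+\E\big[\KL(p\|p^i)-\KL(pK_{\theta^j}\|p^iK_{\theta^j})\big].$$
Both terms are nonnegative, and the drops sum to at most $cn$. Hence, for a uniformly random coordinate $J$, each of the two terms has mean at most $c$. In particular, the quantity $\Gamma$ of Claim~\ref{clm:walk} has mean at most $kc$.

Let $\pi$ be the law of $(r,q,d)=((J,R_J),Q_J,D_J)$ under $\mathbf{P}$. As before, $\KL(\pi_{\cQ}\|\mu)\le c$. Doubly stochastic matrices do not decrease entropy, so telescoping over the same states gives
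$$0\le H(Z|\theta^1,\ldots,\theta^n)-H(Q)=\sum_j\Big(\E\big[H(pK_{\theta^j})-H(p)\big]-H(D_j|R_j,Q_j)\Big).$$
By Claim~\ref{clm:walk}, $H(d|r,q)=O(k^5c)$.

In the strategy $\beta_r$, each player $i$ independently samples an answer from the $\mathbf{P}^i$-law of $A^i_J$ given $r$ and $q|_i$, and answers arbitrarily if this law is undefined. By the conditional independence above, the answer projects to $d$ with probability $\mathbf{P}^i(d|r,q)$. So
$$\Pr_\pi[\beta_r\text{ loses on }q]\le\sum_i\E\big[-\ln\mathbf{P}^i(d|r,q)\big]\le k\big(H(d|r,q)+c\big)=O(k^6c).$$
Take the weights $w^i_r=(P_i\sqrt{f_r})^2$, where $f_r(q)=\pi(r,q)/\mu(q)$. For uniform $\theta$ we have $P_ig=\E_\theta[g\circ\theta_i]$, and hence $\max_i|P_ig-g|\le\E_\theta\Delta$. The tuple $\theta^J$ is independent of $r$, so Claim~\ref{clm:walk} gives
$$\sum_r\E_\mu\max_i|w^i_r-f_r|\le\E\big[2\langle g,\Delta\rangle+\|\Delta\|^2\big]=O\big(\sqrt{kc}+k^3c\big).$$
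Lemma~\ref{lem:root} now proves~\eqref{eq:goal}.\qed

\appendix

\section{Proof of Theorem~\ref{thm:lower}}

We use the correlated sampling method of~\cite{Raz11,BHHRRS08}. In both games the verifier picks a uniform player $i\in[k]$ and, independently, a pair $(u,x)$ with $u$ uniform in $\mathbb{Z}_m$. Player $i$ receives $(i,x)$, and every other player receives $(i,u)$. For each game we describe strategies $\beta_r$, $r\in\mathbb{Z}_m$, and distributions $p(\cdot|u)$ such that $\beta_r$ wins whenever $p(r|u)>0$. We write $\bar p(r|x)=\E[p(r|u)\mid x]$ and $\kappa=\E\KL(p(\cdot|u)\|\bar p(\cdot|x))$.

In $G_1$, $x$ is uniform in $\{u,u+1\}$ and the answers are bits. All projections are the identity, except that the bit of player $i$ is flipped when $(u,x)=(m-1,0)$. For fixed $i$, the $2m$ equally likely constraints form an inconsistent cycle, and any $2m-1$ of them can be satisfied. So $\val(G_1)=1-1/(2m)$. Let $\beta_r$ be a strategy that wins whenever $u\ne r$. We use the sine profile, as in~\cite{AK09}:
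$$p(r|u)=\frac2m\sin^2\frac{\pi(r-u)}m.$$
Then $\sum_r(\sqrt{p(r|u)}-\sqrt{p(r|u+1)})^2=O(m^{-2})$ and $p(\cdot|u)\le2\bar p(\cdot|x)$. Fact~\ref{fact:hell} gives $\kappa=O(m^{-2})$.

In $G_2$, $x$ is constant and the answers lie in $\mathbb{Z}_m$. The projection of player $i$ is the identity, and all the other projections are the constant $u$. Thus player $i$ has to guess $u$, and $\val(G_2)=1/m$. Let $\beta_r$ guess $r$, and let $p(\cdot|u)$ be the point mass at $u$. Here $\kappa=\ln m$.

In either repeated game, apply Lemma~\ref{lem:sample} to the product strategies indexed by $\vec r\in\mathbb{Z}_m^n$. The weight $w^i_{\vec r}$ is a product over the coordinates $\ell$. The factor is $\bar p(r_\ell|x_\ell)$ if player $i$ was picked in coordinate $\ell$, and $p(r_\ell|u_\ell)$ otherwise. The weights of each player sum to $1$, so the denominator of~\eqref{eq:sample1} is at most $k$.

Draw the questions, and then draw $\vec r$ from $p(\vec r\,|\vec u)=\prod_\ell p(r_\ell|u_\ell)$. The strategy indexed by $\vec r$ wins every coordinate. For each $i$, $\ln(p(\vec r\,|\vec u)/w^i_{\vec r})$ is a sum of $n$ independent, identically distributed, bounded variables of mean $\kappa/k$. By the law of large numbers, with probability $1-o(1)$ all $k$ of these sums are at most $(\kappa/k+o(1))n$. So the numerator of~\eqref{eq:sample1} has mean at least $\exp(-(\kappa/k+o(1))n)$. The $n$th root of the repeated value therefore has lower limit at least $e^{-\kappa/k}$, which proves both bounds.\qed

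\end{document}
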